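\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\tg}{\tilde g}
\newcommand{\av}{\mathrm{av}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Ricci flow on manifolds with cone singularities along an edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
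We develop a linear theory for parabolic systems near a cone singularity of codimension two and use it to construct a Ricci flow that keeps the singularity. In every dimension and for every cone angle less than $2\pi$, we prove short time existence and uniqueness up to diffeomorphisms, with no K\"ahler, orbifold or symmetry assumption. At positive times, the scalar curvature and all time derivatives of the metric are bounded. For sufficiently regular data the full curvature stays bounded if the angle is less than $\pi$. This fails for every angle between $\pi$ and $2\pi$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Ricci flow of Riemannian metrics that are conical along a submanifold of codimension two. Let $M$ be a closed connected manifold of dimension $n\ge 3$ and let $\Sigma\subset M$ be a closed embedded submanifold of codimension two, which we call the edge. Fix $\beta\in(0,1)$. We identify a neighborhood of $\Sigma$ with a disc bundle in its normal bundle and use polar coordinates $(\rho,\theta)$ in the fibres. A \emph{background metric} is a smooth metric on $M\setminus\Sigma$ which near $\Sigma$ has the form
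\begin{equation}\label{eqn:background}
\tg=d\rho^2+\beta^2\rho^2(d\theta+A)^2+g_\Sigma ,
\end{equation}
where $A$ is a connection form and $g_\Sigma$ is a metric on $\Sigma$. Its cone angle is $2\pi\beta$. The edge-cone metrics of Atiyah and LeBrun \cite{AL} are those of the form $\tg+O(\rho^{1+\alpha})$, with corresponding bounds on derivatives. Since these metrics are incomplete, the Ricci flow equation alone does not determine their evolution. A singularity may be smoothed out \cite{Simon,CHL} or sent to infinity \cite{Topping}. We look for a flow that keeps both the edge and the angle.

We write the equation in the form
\begin{equation}\label{eqn:flow}
\partial_t g=-2\Ric(g)+L_Zg\qquad\text{on } M\setminus\Sigma .
\end{equation}
Pulling back by the local flow of $-Z$ turns this into $\partial_tg=-2\Ric(g)$. In other words, $g$ defines a Ricci flow space-time whose time vector field is $\partial_t-Z$. The behavior at the edge is prescribed by the spaces $\E^{k,\alpha}$ of Section \ref{subsec:spaces}. Roughly, a tensor lies in $\E^{k,\alpha}$ if it is a rotation invariant $C^{k,\alpha}$ tensor plus an error $O(\rho^{k+\alpha})$. A \emph{cone metric} is a metric in $\E^{1,\alpha}$ which is uniformly equivalent to $\tg$. All its tangent cones along $\Sigma$ have angle $2\pi\beta$, and every metric of Atiyah and LeBrun is a cone metric for small $\alpha$. An \emph{edge flow} is a solution of \eqref{eqn:flow} in which $g\in\E^{1,\alpha}$ is uniformly equivalent to $\tg$ and $Z\in\E^{0,\alpha}$. The last condition makes $Z$ tangent to $\Sigma$.

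On surfaces, the angle preserving flow was constructed by Yin \cite{Yin} and by Mazzeo, Rubinstein and Sesum \cite{MRS}. For K\"ahler metrics with a cone angle along a divisor it is due to Chen and Wang \cite{CW}. In both settings the flow reduces to a scalar equation. Orbifold metrics, for which $1/\beta$ is an integer, can be treated on local covers \cite{HamOrb}.

The closest results for general Riemannian metrics concern the Ricci--DeTurck flow. Vertman \cite{Vertman} constructed it on edge spaces under spectral conditions on the cross-section, and further conditions are needed there to return to the Ricci flow; see also \cite{KV}. Marxen and Vertman \cite{MV} obtained, from any incomplete metric of bounded curvature, a Ricci--DeTurck flow that stays uniformly equivalent to it. Their theorem applies to \eqref{eqn:background}, but it gives neither the asymptotics at $\Sigma$ nor uniqueness. As far as we know, the existence of a canonical angle preserving Ricci flow for general metrics with a codimension two edge has remained open.

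Our first two theorems settle this problem for all angles less than $2\pi$. We write $\nu=1/\beta$ and assume throughout that
\begin{equation}\label{eqn:alpha}
0<\alpha<\min\{1,\nu-1\}.
\end{equation}

\begin{thm}\label{thm:main1}
For every cone metric $g_0$ there are $T>0$ and an edge flow $(g,Z)$ on $[0,T]$ with $g(0)=g_0$. It is smooth on $(M\setminus\Sigma)\times(0,T]$.
\end{thm}

\begin{thm}\label{thm:main2}
Let $(g_1,Z_1)$ and $(g_2,Z_2)$ be edge flows on $[0,T]$ with $g_1(0)=g_2(0)$. Then there are isometries $\Psi_t:(M\setminus\Sigma,g_1(t))\to(M\setminus\Sigma,g_2(t))$, of class $C^1$ in $(x,t)$, such that $\Psi_0=\mathrm{id}$ and
\begin{equation}\label{eqn:equiv}
\partial_t\Psi=D\Psi(Z_1)-Z_2\circ\Psi .
\end{equation}
\end{thm}

Equation \eqref{eqn:equiv} says that $\Psi$ matches the time vector fields, so the two space-times are isomorphic.

The main obstacle is the gauge. Let $w=\rho e^{i\beta\theta}$ be the flat coordinate on the cone. If $\beta>1/2$, the tensor $\re(\bar w^{2-\nu}dw^2)$ is bounded and harmonic, so the linearized Ricci--DeTurck flow produces it. However, its DeTurck vector field has size $\rho^{1-\nu}$ and its linearized scalar curvature has size $\rho^{-\nu}$. The other harmonic tensor in the same Fourier mode is $\re(w^{\nu-2}dw^2)$, which is unbounded. Such modes are familiar from the deformation theory of hyperbolic cone manifolds \cite{HK,MM}.

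Our way around this has parallels in Yin's analysis on surfaces \cite{Yin}. He works in H\"older spaces scaled by the distance to the tip, solves linear equations by exhausting the cone with domains with boundary, and inverts the Laplacian one Fourier mode at a time. In his expansion of the conformal factor, nothing depends on $\theta$ below the order $\rho^{\nu}$. We construct a gauge in which the same is true of the whole metric in any dimension. Only three Fourier modes are in the way, and a term of order zero added to DeTurck's vector field \cite{DeTurck} moves their exponents above $\nu$. The linear problem then splits into a Euclidean heat equation for the invariant part and a part that a power of $\rho$ controls. Lower order modifications of this gauge have also been used in general relativity, see for instance \cite{HV}.

As on surfaces, time derivatives cost no regularity at the singularity.

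\begin{thm}\label{thm:main3}
The flow constructed in Theorem \ref{thm:main1} satisfies $t^l\partial_t^lg\in\E^{1,\alpha}$ for every $l$. Its scalar curvature $R$ is bounded on $(M\setminus\Sigma)\times[\delta,T]$ for every $\delta>0$, and $\inf R(\cdot,t)$ is nondecreasing on $(0,T]$.
\end{thm}

For the full curvature tensor, there is a threshold at the angle $\pi$ which has no counterpart on surfaces.

\begin{thm}\label{thm:main4}
\begin{enumerate}
\item Suppose that $\beta<1/2$ and $\alpha<\nu-2$, and that the cone metric $g_0$ lies in $\E^{2,\alpha}$ and is smooth on $M\setminus\Sigma$. Then there is an edge flow $g\in\E^{2,\alpha}$ starting from $g_0$. There is also a smooth solution of $\partial_t\bar g=-2\Ric(\bar g)$ on $(M\setminus\Sigma)\times[0,T]$ with bounded curvature, such that $\bar g(0)=g_0$ and $\bar g(t)$ is isometric to $g(t)$.
\item Suppose that $1/2<\beta<1$. Then every $(M,\Sigma)$ carries a cone metric of bounded curvature from which no edge flow has bounded curvature on any interval $[0,\delta]$, $\delta>0$.
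\end{enumerate}
\end{thm}

Section \ref{sec:linear} contains the function spaces, the gauge and the linear theory. The four theorems are proved in Sections \ref{sec:existence} to \ref{sec:angle}, in order. Two routine lemmas are proved in the appendices. We use without comment the Schauder and $L^p$ theory of uniformly parabolic equations, in the interior and up to the initial time \cite{LSU}.

We end with some conventions. Put $m=n-2$. Let $K$ be the product of $\Real^m$ with the flat cone of angle $2\pi\beta$, tip removed. On each sector of $K$, the functions $w$ and $y\in\Real^m$ are Euclidean coordinates. An \emph{edge chart} of $M$ consists of normal coordinates $y$ at a point of $\Sigma$ and an orthonormal frame of the normal bundle for which $A$ vanishes at that point. Components of tensors refer to $(w,\bar w,y)$ unless we say otherwise. Products of $1$-forms are symmetric products, and $\tg$ identifies $1$-forms with vector fields. Our $\beta$ is $\beta+1$ in the notation of \cite{Yin}.

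\begin{rem}
The normal bundle need not be orientable, and the proofs are unchanged if the components of $\Sigma$ have different angles. We do not treat angles larger than $2\pi$ or the long time behavior. The angle $\pi$ is covered by the first three theorems but not by the fourth.
\end{rem}

\section{Linear equations near the edge}\label{sec:linear}

In this section, we solve two linear equations. One is the linearized flow, and the other is needed to put a given flow into our gauge. We define the spaces in Section \ref{subsec:spaces} and the gauge in Section \ref{subsec:gauge}. The equations are solved on $K$ in Section \ref{subsec:model} and on $M$ in Section \ref{subsec:global}.

\subsection{Function spaces}\label{subsec:spaces}

A tensor defined near the edge is \emph{invariant} if the rotations $\theta\mapsto\theta+\mathrm{const}$ preserve it. We write $u^{\av}$ for the average of $u$ under these rotations, and $u^\perp=u-u^{\av}$. An invariant tensor, written in the coordinates $(w,y)$ on a sector, extends by rotating $w$ to a tensor on $(\mathbb C\setminus\{0\})\times\Real^m$. We call this its \emph{unfolding}. The unfolding of $\tg=\abs{dw+i\beta wA}^2+g_\Sigma$ is smooth across $w=0$. An \emph{invariant polynomial} is an invariant tensor whose components are polynomials in $w,\bar w,y,t$. In its degree, $t$ is counted twice.

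All our smallness conditions will come from rescaling. Let $M_\lambda$ be $M$ with the background metric $\lambda^2\tg$, for large $\lambda$. On $M_\lambda$ we again write $\tg,\rho,w,y$ for the rescaled objects, and we use the time interval $[0,1]$. As $\lambda\to\infty$, the edge charts of $M_\lambda$ converge smoothly to $K$ after unfolding.

An \emph{edge cell} of size $r\le1$, in an edge chart centered at $y_0$, is a set
\[
Q=\{r/2<\rho<2r,\ \abs{y-y_0}<r,\ \abs{t-t_0}<r^2,\ 0\le t\le1\}.
\]
An \emph{interior cell} is the product of $[0,1]$ with a ball of small fixed radius whose center has $\rho\ge1$. We denote by $\abs{u}_{l,Q}$ the parabolic $C^{l+\alpha}$ norm of the components of $u$, computed after $Q$ has been scaled to unit size. On an edge cell it is computed sector by sector. These are the scaled norms of \cite[Section 2.1]{Yin}, with the variables $y$ added.

\begin{defn}
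Let $k\in\{-1,0,1,2\}$. The norm $\norm{u}_k$ of the space $\E^{k,\alpha}$, on $M_\lambda$ or on $K$, is the least $N$ with the following two properties.
\begin{enumerate}
\item On every interior cell, $\abs{u}_{k+1,Q}\le N$.
\item For every edge cell $Q$ of size $r$ there is an invariant polynomial $P_Q$ of degree at most $k$, whose coefficients at $(0,y_0,t_0)$ are bounded by $N$, such that
\[
\abs{u-P_Q}_{k+1,Q}\le Nr^{k+\alpha}.
\]
For $k=-1$ we take $P_Q=0$.
\end{enumerate}
\end{defn}

A tensor on $M\times[0,T]$ is in $\E^{k,\alpha}$ if the same conditions hold for all cells below some fixed size. Tensors on $M$ are regarded as constant in time. The resulting class does not depend on the fibre metric, on $A$ or on $g_\Sigma$, because the changes of coordinates involved are smooth and commute with rotations.

Unless we say otherwise, constants on $M_\lambda$ depend only on $n,\alpha,\beta$, provided that $\lambda\ge\lambda_0(\tg)$. The next lemma is proved in Appendix \ref{app:calculus}.

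\begin{lem}\label{lem:calculus}
\begin{enumerate}
\item The inclusion and $\tilde\nabla$ are bounded from $\E^{k,\alpha}$ to $\E^{k-1,\alpha}$, and $\partial_t$ is bounded from $\E^{k,\alpha}$ to $\E^{k-2,\alpha}$, whenever the target space is defined.
\item For tensor products and contractions, $\norm{u*v}_k\le C\norm u_k\norm v_{\max\{k,0\}}$. Let $k\geq0$, and let $\Phi(x,u)$ be smooth in the unfolded point $x$ and in $u$ and commute with rotations. Then $\Phi(x,u)\in\E^{k,\alpha}$ for $u\in\E^{k,\alpha}$, with a bound depending on $\Phi$ and $\norm u_k$.
\item On an edge cell of size $r$, $\abs{u^\perp}_{k+1,Q}\le C\norm u_kr^{k+\alpha}$.
\item Elements of $\E^{0,\alpha}$ are $C^\alpha$ up to the edge, with invariant boundary values. In particular, a vector field in $\E^{0,\alpha}$ is tangent to $\Sigma$, and the normal component of $V\in\E^{1,\alpha}$ is at most $C\norm V_1\rho$.
\item Let $u\in\E^{k,\alpha}$ on $M\times[0,T]$, with $k\ge0$. Let $u_\lambda$ be the tensor on $M_\lambda$ with components $u(x/\lambda,t/\lambda^2)$. Then
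\[
\limsup_{\lambda\to\infty}\norm{u_\lambda}_k\le C\sup\abs{u(0)}_{\tg}.
\]
\end{enumerate}
\end{lem}

\subsection{The gauge}\label{subsec:gauge}

Let $\omega=d\rho+i\beta\rho(d\theta+A)$. Near the edge, a symmetric tensor can be written uniquely as
\begin{equation}\label{eqn:components}
h=s\abs\omega^2+\re(q\,\omega^2)+2\re(b_a\omega)\,dy^a+h_{ab}\,dy^ady^b ,
\end{equation}
with $q$ and $b_a$ complex valued. Let $q_p$ and $b_{a,p}$ be the terms proportional to $e^{ip\theta}$ in their Fourier series. Fix a cut-off function $\chi(\rho)$ on $M_\lambda$ which is $1$ for $\rho\le1/2$ and $0$ for $\rho\ge1$. We define
\begin{equation}\label{eqn:Y}
Y(h)=\frac{4\chi}{\rho}\Big(\re\big((q_1+q_2)\,\omega\big)+\re(b_{a,1})\,dy^a\Big).
\end{equation}
This $1$-form is globally defined. Indeed, a shift of $\theta$ does not change it, and reversing $\theta$ replaces $\omega$, $q_p$ and $b_{a,p}$ by their conjugates. The operator $Y$ vanishes on invariant tensors and commutes with multiplication by invariant functions. By Lemma \ref{lem:calculus}(3), it is bounded from $\E^{k,\alpha}$ to $\E^{k-1,\alpha}$.

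For $g=\tg+h$, our gauge is the vector field
\begin{equation}\label{eqn:W}
W(g)^c=g^{ab}\big(\Gamma(g)^c_{ab}-\Gamma(\tg)^c_{ab}\big)-Y(h)^c ,
\end{equation}
where the indices now run over all coordinates. Its linearization at $\tg$ is $W'(h)=\dv h-\frac12d\tr h-Y(h)$. Write $\cD V=L_V\tg$. The two operators we need are
\begin{align*}
\cL h&=\partial_th+2\Ric'(h)-\cD W'(h)=\partial_th-\triangle_Lh+\cD Y(h),\\
\cM V&=\partial_tV-W'(\cD V)=\partial_tV-\triangle V-\Ric(V)+Y(\cD V).
\end{align*}
Here $\triangle_L$ is the Lichnerowicz Laplacian, and all quantities refer to $\tg$.

\subsection{The equations on the flat cone}\label{subsec:model}

\begin{prop}\label{prop:model}
The following statements hold on $K\times[0,1]$.
\begin{enumerate}
\item Let $k\in\{1,2\}$ with $k+\alpha<\nu$. For every symmetric tensor $F\in\E^{k-2,\alpha}$ there is a unique $h\in\E^{k,\alpha}$ with $\cL h=F$ and $h(0)=0$. Moreover, $\norm h_k\le C\norm F_{k-2}$.
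\item For every $1$-form $F\in\E^{0,\alpha}$ there is a unique $V\in\E^{2,\alpha}$ with $\cM V=F$ and $V(0)=0$. Moreover, $\norm V_2\le C\norm F_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\gamma=k+\alpha$, with $k=2$ in the second case. Thus $\gamma<\nu$ in the first case and $\gamma<\nu+1$ in the second. We may assume that $\norm F_{k-2}=1$. Both operators commute with rotations, so we treat $F^{\av}$ and $F^\perp$ separately.

\smallskip
{\bf Step 1.} Suppose that $F$ is invariant. On invariant tensors the terms containing $Y$ vanish, and the unfolded equation is the heat equation on $\Real^n$. Let $u$ be the heat potential of the unfolding of $F$. It is invariant, and it is bounded in the parabolic H\"older space $C^{\gamma}$. For $k=2$ this follows from Lemma \ref{lem:calculus}(4) and the Schauder estimate. For $k=1$ it is Lemma \ref{lem:potential}.

Given an edge cell $Q$, let $P$ be the Taylor polynomial of $u$ of degree $k$ at $(0,y_0,t_0)$. It is invariant, and $\abs{u-P}\le Cr^\gamma$ on a slightly larger cell. The tensor $(\partial_t-\triangle)P$ is zero if $k=1$ and equals $F(0,y_0,t_0)$ if $k=2$. Hence
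\[
\abs{(\partial_t-\triangle)(u-P)}_{k-1,Q}\le Cr^{\gamma-2},
\]
and the same holds on the larger cell. If that cell meets $t=0$, the initial value of $u-P$ is a polynomial of size $O(r^\gamma)$. The scaled Schauder estimate now gives $\abs{u-P}_{k+1,Q}\le Cr^\gamma$. Uniqueness holds because a set of codimension two is removable for bounded solutions of the heat equation.

\smallskip
{\bf Step 2.} We write out the equations for the other Fourier modes. Let $\phi=\beta\theta$ and $D=\rho\partial_\rho$, so that $\omega=e^{-i\phi}dw$. Write $V=\re(u\,\omega)+v_ady^a$. The Euclidean components of $h$ and $V$ are $s$, $h_{ab}$, $v_a$ and
\[
\hat q=e^{-2i\phi}q,\qquad \hat b_a=e^{-i\phi}b_a,\qquad \hat u=e^{-i\phi}u .
\]
In the $p$-th mode each of them is proportional to $e^{ij\phi}$, where
\[
j=p\nu\ \text{ for } s,h_{ab},v_a,\qquad j=p\nu-1\ \text{ for } b_a,u,\qquad j=p\nu-2\ \text{ for } q .
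\]
On such a function,
\begin{equation}\label{eqn:polar}
\triangle=\triangle_y+\rho^{-2}(D+j)(D-j),\qquad \bar w^{-1}\partial_w=\tfrac12\rho^{-2}(D+j).
\end{equation}
The components of $\cD V$ are
\begin{equation}\label{eqn:DV}
\hat q=2\partial_w\hat u,\quad s=2\re\partial_{\bar w}\hat u,\quad \hat b_a=\partial_a\hat u+2\partial_wv_a,\quad h_{ab}=\partial_av_b+\partial_bv_a .
\end{equation}
Where $\chi=1$, the components of $Y(h)$ are
\begin{equation}\label{eqn:Yflat}
\hat u=\frac{4(\hat q_1+\hat q_2)}{\bar w},\qquad v_a=\frac{2\hat b_{a,1}}{\bar w}+\frac{2\overline{\hat b_{a,1}}}{w}.
\end{equation}

We call $q_1,q_2,b_{a,1}$ the exceptional modes of $h$, and $u_1,u_2,v_{a,1}$ the exceptional modes of $V$. The mode $v_{a,-1}$ is the conjugate of $v_{a,1}$ and needs no separate treatment. By \eqref{eqn:polar}--\eqref{eqn:Yflat}, an exceptional mode $f$ satisfies, for $\rho\le1/2$,
\begin{equation}\label{eqn:mode}
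\partial_tf-\triangle_yf-\rho^{-2}(D-\sigma_-)(D-\sigma_+)f=\text{source},
\end{equation}
with the following exponents.
\[
\begin{array}{c|c|c|c}
\text{mode}&\text{radial operator}&\sigma_-&\sigma_+\\ \hline
q_p\ (p=1,2)&(D+j)(D-j-4)&2-p\nu&p\nu+2\\
b_{a,1}&(D+j)(D-j-2)&1-\nu&\nu+1\\
u_p\ (p=1,2)&(D+j)(D-j-4)&1-p\nu&p\nu+3\\
v_{a,1}&(D+j)(D-j-2)&-\nu&\nu+2
\end{array}
\]
In every row $\sigma_-<\gamma<\sigma_+$. For $\rho\ge1/2$, the operator on the left of \eqref{eqn:mode} is replaced by a uniformly parabolic one with bounded smooth real coefficients.

The sum of all remaining modes with $p\ne0$ satisfies the ordinary heat equation with a source. For $\cL$ these modes have $\abs j\ge\nu$, since the smallest possible values of $\abs j$ are $\nu$, $2\nu-1$, $3\nu-2$ and $\nu+1$. For $\cM$ they have $\abs j\ge\nu+1$, the smallest values being $\nu+1$, $2\nu$ and $3\nu-1$. In both cases $\abs j\ge\mu$ for some $\mu>\gamma$.

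The system is triangular. For $\cL$ we order the unknowns as $(q_1,q_2)$, then $b_{a,1}$, then the rest. For $\cM$ we order them as $(u_1,u_2)$, then $v_{a,1}$, then the rest. Each source is the corresponding part of $F$ plus terms of the form $\rho^{-1}\partial f$ and $\rho^{-2}f$, supported in $\rho\le1$, where $f$ is an earlier unknown. In particular, the second term of $v_a$ in \eqref{eqn:Yflat} contributes to $b_{a,-1}$ and not to $b_{a,1}$.

\smallskip
{\bf Step 3.} By Lemma \ref{lem:calculus}(3) and the triangular structure, it remains to solve each equation of Step 2 with the following bounds. If the source has $\abs{\cdot}_{k-1,Q}\le r^{\gamma-2}$ on all cells, then the solution has $\abs{\cdot}_{k+1,Q}\le Cr^\gamma$. Here $r=1$ for interior cells.

Choose a smooth positive function $\psi(\rho)$ equal to $\rho^\gamma$ for $\rho\le1/2$ and to $1$ for $\rho\ge1$. We have
\[
-\rho^{-2}(D-\sigma_-)(D-\sigma_+)\rho^\gamma=(\gamma-\sigma_-)(\sigma_+-\gamma)\rho^{\gamma-2},
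\]
and the constant on the right is positive. So for large $\Lambda$, the operator in \eqref{eqn:mode} maps $B=e^{\Lambda t}\psi$ to a function which is at least $c\min\{\rho,1\}^{\gamma-2}$.

For $\delta>0$, solve the equation on $\{\rho>\delta\}$ with zero initial and boundary values, in the class of bounded functions. For an exceptional mode, the maximum principle gives $\abs f\le CB$. For the sum $f$ of the remaining modes, let $U=\norm f_{L^2(d\theta)}$. Wherever $U>0$,
\[
\partial_tU-\triangle_yU-\rho^{-2}(D+\mu)(D-\mu)U\le C\min\{\rho,1\}^{\gamma-2},
\]
and therefore $U\le CB$ as well. These bounds do not depend on $\delta$. Scaled interior estimates turn them into the required bounds on every cell that stays away from $\rho=\delta$. A subsequence then converges to a solution as $\delta\to0$.

For uniqueness, consider a solution in $\E^{k,\alpha}$ with zero source and zero initial value. It is $O(\rho^\gamma)$ at the edge. Let $B'$ be the barrier with an exponent slightly smaller than $\gamma$. For every $\varepsilon>0$, the function $\abs f$, or $U$, is below $\varepsilon B'$ near the edge, and hence everywhere by the maximum principle. Thus the unknowns vanish one after another.
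\end{proof}

\subsection{The equations on the manifold}\label{subsec:global}

\begin{thm}\label{thm:linear}
For $\lambda\ge\lambda_0(\tg)$, both statements of Proposition \ref{prop:model} hold on $M_\lambda\times[0,1]$. The constant $C$ depends only on $n,\alpha,\beta$.
\end{thm}

\begin{proof}
We give the proof for $\cL$; the one for $\cM$ is the same. Fix a large number $\ell$. For large $\lambda$, cover $M_\lambda$ with bounded multiplicity by edge charts and by normal coordinate balls in $\{\rho>2\}$, all of radius comparable to $\ell$. Choose subordinate functions $\chi_a$ with $\sum\chi_a^2=1$ and $\abs{\tilde\nabla^l\chi_a}\le C_l\ell^{-l}$, which depend only on $y$ in the region $\rho\le2$.

Let $\cL_a$ be the operator of Proposition \ref{prop:model} in an edge chart and the Euclidean heat operator in the other charts. Let $S_a$ be its inverse with zero initial value. We estimate two error terms as operators from $\E^{k,\alpha}$ to $\E^{k-2,\alpha}$. For fixed $\ell$, the norm of $(\cL-\cL_a)\chi_a$ tends to zero as $\lambda\to\infty$, by the smooth convergence of the charts. Since $Y$ commutes with $\chi_a$, the commutators of $\cL$ and $\cL_a$ with $\chi_a$ have norm at most $C/\ell$.

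Hence $SF=\sum_a\chi_aS_a(\chi_aF)$ satisfies
\[
\norm{SF}_k\le C\norm F_{k-2},\qquad \norm{\cL SF-F}_{k-2}\le(C/\ell+o(1))\norm F_{k-2}.
\]
Taking first $\ell$ and then $\lambda$ large, we obtain a bounded right inverse from a Neumann series. If $h(0)=0$, then $\chi_ah=S_a\cL_a(\chi_ah)$ by uniqueness in the charts. The same error estimates give
\[
\norm h_k\le C\norm{\cL h}_{k-2}+(C/\ell+o(1))\norm h_k ,
\]
which proves uniqueness.
\end{proof}

\section{Local existence of the flow}\label{sec:existence}

In this section, we prove Theorem \ref{thm:main1} by solving \eqref{eqn:flow} with $Z=W(g)$. For $g=\tg+h$ on $M_\lambda$, set
\[
\cN(h)=\partial_tg+2\Ric(g)-L_{W(g)}g .
\]
By DeTurck's computation \cite{DeTurck}, the equation $\cN(h)=0$ has the coordinate form
\begin{equation}\label{eqn:quasi}
\partial_tg=g^{ab}\partial_a\partial_bg+B(x,g,\partial g)-L_{Y(h)}g .
\end{equation}
Here $B$ is smooth in the unfolded coordinates, commutes with rotations, and is polynomial in $g$, $g^{-1}$ and $\partial g$.

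Let $k\in\{1,2\}$ with $k+\alpha<\nu$. By Lemma \ref{lem:calculus} and the Neumann series for $g^{-1}$, the map $\cN$ is analytic from a fixed ball of $\E^{k,\alpha}$ to $\E^{k-2,\alpha}$. We can write
\begin{gather}
\cN(h)=2\Ric(\tg)+\cL h+\mathcal Q(h),\qquad \mathcal Q(0)=0,\nonumber\\
\norm{\mathcal Q(h)-\mathcal Q(h')}_{k-2}\le C(\norm h_k+\norm{h'}_k)\norm{h-h'}_k .\label{eqn:Q}
\end{gather}

\begin{prop}\label{prop:small}
There are $\varepsilon_1>0$ and $C_1$, depending only on $n,\alpha,\beta$, such that the following holds for $\lambda\ge\lambda_0(\tg)$.
\begin{enumerate}
\item Two solutions of $\cN(h)=0$ with $\norm h_k\le\varepsilon_1$ and the same initial value coincide.
\item If $\eta=\norm{h_0}_k+\norm{\Ric(\tg)}_{k-2}\le\varepsilon_1/C_1$, then there is a solution with $h(0)=h_0$ and $\norm h_k\le C_1\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cL^{-1}$ be the inverse given by Theorem \ref{thm:linear}. The solutions with initial value $h_0$ are the fixed points of
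\[
h\mapsto h_0-\cL^{-1}\big(2\Ric(\tg)+\cL h_0+\mathcal Q(h)\big).
\]
By \eqref{eqn:Q}, this map has Lipschitz constant at most $1/2$ on a ball of some radius $\varepsilon_1$. Its value at $0$ has norm at most $C\eta$. Both statements follow.
\end{proof}

We also record the interior regularity of these solutions.

\begin{lem}\label{lem:interior}
The solution is smooth on $(M\setminus\Sigma)\times(0,1]$, and up to $t=0$ if $g_0$ is smooth on $M\setminus\Sigma$. Let $P_Q$ be the polynomials of $g$ in $\E^{1,\alpha}$. For every $l$ and $\delta>0$, on edge cells of size $r$ contained in $\{t\ge\delta\}$,
\[
\abs{g-P_Q}_{l,Q}\le C(l,\delta)\,r^{1+\alpha}.
\]
\end{lem}

\begin{proof}
Since $Y(h)=Y(g-P_Q)$, the tensor $r^{-1-\alpha}(g-P_Q)$ satisfies a rescaled form of \eqref{eqn:quasi} on a cell of unit size. The term $B$ is multiplied there by $r^{1-\alpha}$. The last term is of first order, and the Fourier projections in it preserve H\"older spaces on cells. So each application of the Schauder estimate, on a slightly smaller cell, gains one derivative. The same argument applies on interior cells, and up to $t=0$ for smooth data.
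\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By Lemma \ref{lem:calculus}(4), $g_0$ has continuous invariant boundary values. They have the form $s(y)\abs{dw}^2+g_{ab}(y)dy^ady^b$. Given $\varepsilon>0$, we approximate $s$ and $g_{ab}$ by smooth data and absorb the approximation of $s$ into the fibre metric. With a partition of unity, we obtain a background metric such that $\abs{g_0-\tg}_{\tg}\le\varepsilon$.

By Lemma \ref{lem:calculus}(5), the tensor $h_0=\lambda^2(g_0-\tg)$ has $\norm{h_0}_1\le C\varepsilon$ on $M_\lambda$ for large $\lambda$. The norm of $\Ric(\tg)$ is $O(\lambda^{-2})$. So Proposition \ref{prop:small} applies with $k=1$ when $\varepsilon$ is small. The vector field $Z=W(g)$ lies in $\E^{0,\alpha}$. Scaling back gives an edge flow on $[0,\lambda^{-2}]$.
\end{proof}

\section{Uniqueness of the flow}\label{sec:uniqueness}

In this section, we prove Theorem \ref{thm:main2}. As in Hamilton's argument on closed manifolds \cite{HamSing}, we move both flows into the gauge \eqref{eqn:W}. We solve for the map that pulls back the given flow, rather than for its inverse. In this way the nonlocal operator $Y$ acts on a fixed domain.

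\subsection{Changes of coordinates}

Let $\Psi_t$ be a family of homeomorphisms of $M$ which preserve $\Sigma$ and are diffeomorphisms of $M\setminus\Sigma$. Near the edge, orient the target chart so that $\Psi$ preserves the direction of $\theta$. Then $(w\circ\Psi,y\circ\Psi)$ has the same monodromy as $(w,y)$, and we may read it as a vector field on $K$. We call $\Psi$ \emph{admissible} if it is uniformly bi-Lipschitz for $\tg$ and its coordinate expressions are locally in $\E^{2,\alpha}$.

\begin{lem}\label{lem:compose}
Pull-back by an admissible family is bounded on $\E^{0,\alpha}$ and on $\E^{1,\alpha}$. The bound depends only on the bi-Lipschitz constant and the local $\E^{2,\alpha}$ norms.
\end{lem}

\begin{proof}
Let $u\in\E^{k,\alpha}$ with $k\in\{0,1\}$, and let $Q$ be an edge cell of size $r$. Its image lies at distance comparable to $r$ from the edge and is covered by a bounded number of cells of comparable size. By \eqref{eqn:overlap}, a single invariant polynomial $P$ approximates $u$ to order $r^{k+\alpha}$ on all of them. Let $P'$ be the polynomial of $\Psi$ on $Q$. The chain rule gives
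\[
\abs{u\circ\Psi-P\circ P'}_{k+1,Q}\le C\norm u_kr^{k+\alpha}.
\]
The polynomial $P\circ P'$ is invariant, and its terms of degree greater than $k$ are $O(r^{k+1})$. Finally, the factors $D\Psi$ and $(D\Psi)^{-1}$ lie in $\E^{1,\alpha}$, so Lemma \ref{lem:calculus}(2) applies.
\end{proof}

\begin{lem}\label{lem:gauge}
There are $\varepsilon_2>0$ and $C_2$ with the following property. Let $(\tg+h,Z)$ be an edge flow on $M_\lambda\times[0,1]$ with $\varepsilon:=\norm h_1+\norm Z_0\le\varepsilon_2$, and put $g=\tg+h$. Then there is an admissible family $\Psi$ with $\Psi_0=\mathrm{id}$ such that
\begin{equation}\label{eqn:Psi}
\partial_t\Psi=D\Psi\big(W(\Psi^*g)\big)-Z\circ\Psi .
\end{equation}
The tensor $h'=\Psi^*g-\tg$ solves $\cN(h')=0$, and $\norm{h'}_1\le C_2\varepsilon$.
\end{lem}

\begin{proof}
We look for $\Psi=\exp V$, where $\exp$ is the exponential map of $\tg$ and $V\in\E^{2,\alpha}$ is small with $V(0)=0$. The normal component of $V$ is at most $C\norm V_2\rho$, and the edge is totally geodesic in the unfolded metric. Hence the geodesic $\exp_x(sV)$, $0\le s\le1$, changes $w$ by at most $C\norm V_2\rho$, and it stays in $M\setminus\Sigma$. The map $\Psi_t$ is then a proper local diffeomorphism of $M\setminus\Sigma$ which is homotopic to the identity, so it is a diffeomorphism. By Lemma \ref{lem:calculus}(2), $\Psi$ is admissible with uniform bounds.

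Let $J$ be the differential of $\exp_x$ at $V(x)$. Equation \eqref{eqn:Psi} is equivalent to
\begin{equation}\label{eqn:V}
\partial_tV=J^{-1}D\Psi\big(W(\Psi^*g)-\Psi^*Z\big).
\end{equation}
Both $J^{-1}D\Psi$ and $\Psi^*\tg$ are smooth functions of $(x,V,\partial V)$ that commute with rotations. Taylor's formula and Lemmas \ref{lem:calculus} and \ref{lem:compose} give
\begin{gather*}
\norm{J^{-1}D\Psi-\mathrm{Id}}_1\le C\norm V_2,\qquad \norm{\Psi^*\tg-\tg-\cD V}_1\le C\norm V_2^2,\\
\norm{\Psi^*h}_1+\norm{\Psi^*Z}_0\le C\varepsilon .
\end{gather*}
Moreover, $\norm{W(\tg+h')-W'(h')}_0\le C\norm{h'}_1^2$ for small $h'$. So \eqref{eqn:V} takes the form
\[
\cM V=G(V),\qquad \norm{G(V)}_0\le C\big(\varepsilon+\norm V_2^2\big).
\]
By Theorem \ref{thm:linear}, the map $\cM^{-1}G$ preserves the set
\[
\mathcal B=\{V:\ V(0)=0,\ \norm V_2\le C'\varepsilon\}
\]
for a suitable $C'$ and small $\varepsilon_2$.

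Give $\mathcal B$ the topology of locally uniform convergence on $(M\setminus\Sigma)\times[0,1]$. It is convex, and it is compact by the Arzel\`a--Ascoli theorem. If $V_i\to V$ in $\mathcal B$, then the first two spatial derivatives also converge locally uniformly, and hence so does $G(V_i)$. Every limit point of $\cM^{-1}G(V_i)$ lies in $\mathcal B$ and solves $\cM V'=G(V)$. By uniqueness it equals $\cM^{-1}G(V)$. Thus $\cM^{-1}G$ is continuous, and the Schauder--Tychonoff theorem provides a fixed point.

The estimates above give $\norm{h'}_1\le C_2\varepsilon$. Put $X=\partial_t\Psi\circ\Psi^{-1}$. By \eqref{eqn:Psi}, $\Psi^*(Z+X)=W(\Psi^*g)$, and so
\[
\partial_t(\Psi^*g)=\Psi^*\big(-2\Ric(g)+L_{Z+X}g\big)=-2\Ric(\Psi^*g)+L_{W(\Psi^*g)}\Psi^*g .\qedhere
\]
\end{proof}

To continue past the first time interval, we need to know that isometries are admissible. The identity used below is the classical one for the regularity of isometries \cite{CH}.

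\begin{lem}\label{lem:isometry}
A $C^2$ isometry $\Psi$ of $M\setminus\Sigma$ between two cone metrics $g_1$ and $g_2$ is admissible.
\end{lem}

\begin{proof}
Both metric completions are $M$, so $\Psi$ extends to a bi-Lipschitz homeomorphism that preserves $\Sigma$. In coordinates,
\begin{equation}\label{eqn:isometry}
\partial_a\partial_b\Psi^c=\Gamma(g_1)^d_{ab}\,\partial_d\Psi^c-\big(\Gamma(g_2)^c_{de}\circ\Psi\big)\,\partial_a\Psi^d\,\partial_b\Psi^e .
\end{equation}
The Christoffel symbols lie in $\E^{0,\alpha}$. Hence $\partial^2\Psi$ is bounded, and \eqref{eqn:isometry} also bounds its scaled $C^{1+\alpha}$ norm on every cell.

In particular, $\partial\Psi$ has a limit at each point of the edge. This limit maps the edge to the edge and is an isometry between two invariant inner products. It therefore preserves the normal plane and is conformal on it. With our choice of orientation it is complex linear there, so it is invariant. It follows that $\partial\Psi\in\E^{0,\alpha}$.

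The argument of Lemma \ref{lem:compose}, with a constant polynomial, shows that $\Gamma(g_2)\circ\Psi\in\E^{0,\alpha}$. Now \eqref{eqn:isometry} gives $\partial^2\Psi\in\E^{0,\alpha}$. By Lemma \ref{lem:calculus}(4), the second order Taylor polynomials of $\Psi$ at the edge are invariant and approximate $\Psi$ to order $r^{2+\alpha}$. Hence $\Psi\in\E^{2,\alpha}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}

Choose $\tg$ uniformly close to $g_1(0)=g_2(0)$, as in Section \ref{sec:existence}. Under parabolic rescaling, the components of $Z_i$ acquire a factor $\lambda^{-1}$. By Lemma \ref{lem:calculus}(5), both flows satisfy the hypothesis of Lemma \ref{lem:gauge} on $M_\lambda$ for large $\lambda$, with $C_2\varepsilon\le\varepsilon_1$. Let $\Psi^{(1)}$ and $\Psi^{(2)}$ be the resulting families. Proposition \ref{prop:small}(1) gives
\[
(\Psi^{(1)})^*g_1=(\Psi^{(2)})^*g_2 .
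\]
So $\Psi=\Psi^{(2)}\circ(\Psi^{(1)})^{-1}$ is a family of isometries on a short time interval, and \eqref{eqn:equiv} follows from \eqref{eqn:Psi}.

Now extend $\Psi$ to a maximal interval, with right endpoint $\tau$. By \eqref{eqn:equiv}, $\partial_t\Psi$ is bounded. The maps $\Psi_t$ preserve the distance to $\Sigma$, and \eqref{eqn:isometry} bounds them locally in $C^{3+\alpha}$. Hence they converge as $t\to\tau$ to an isometry $\Psi_\tau$ from $g_1(\tau)$ to $g_2(\tau)$. By Lemmas \ref{lem:isometry} and \ref{lem:compose}, the pull-back of $(g_2,Z_2)$ by the fixed map $\Psi_\tau$ is an edge flow. Its metric agrees with $g_1$ at time $\tau$. If $\tau<T$, the first paragraph extends $\Psi$ beyond $\tau$, which is a contradiction. \qed

\section{Higher regularity of the flow}\label{sec:higher}

In this section, we prove Theorem \ref{thm:main3}. We work on $M_\lambda\times[0,1]$ with the solution $g=\tg+h$ of Section \ref{sec:existence}. We may assume that $\norm h_1$ is as small as we like.

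\subsection{Time derivatives}

We use Angenent's parameter argument \cite{Angenent}. For $\mu$ near $1$, consider the problem
\[
\partial_tg=\mu\big(-2\Ric(g)+L_{W(g)}g\big),\qquad g(0)=g_0 .
\]
It depends analytically on $(\mu,h)$. By \eqref{eqn:Q} and Theorem \ref{thm:linear}, its linearization in $h$ at $\mu=1$ is invertible. The implicit function theorem gives an analytic curve of solutions $\mu\mapsto h_\mu\in\E^{1,\alpha}$. The contraction estimate of Proposition \ref{prop:small} persists for $\mu$ near $1$, so these solutions are unique in a fixed small ball.

For $\mu\le1$, the tensor $h(\cdot,\mu t)$ solves the same problem and lies in that ball. It therefore equals $h_\mu$. Differentiating $l$ times at $\mu=1$, we obtain $t^l\partial_t^lh\in\E^{1,\alpha}$.

\subsection{A maximum principle}

\begin{lem}\label{lem:maximum}
Let $(g,Z)$ be an edge flow and let $f$ be locally Lipschitz. Suppose that a bounded function $u$ is continuous on $(M\setminus\Sigma)\times[t_0,t_1]$ and satisfies, classically for $t>t_0$,
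\[
\partial_tu\le\triangle_gu+Zu+f(u).
\]
If $a'=f(a)$ and $u(t_0)\le a(t_0)$, then $u(t)\le a(t)$ for as long as $a$ exists.
\end{lem}

\begin{proof}
On an edge cell of size $r$, the metric differs by $O(r)$ from a constant tensor $s\abs{dw}^2+g_{ab}dy^ady^b$. Its Christoffel symbols are bounded, and so is $Z$. Therefore, for each fixed $\sigma$,
\begin{equation}\label{eqn:powers}
(\triangle_g+Z)\log\rho=O(\rho^{-1}),\qquad(\triangle_g+Z)\rho^\sigma=\big(\sigma^2s^{-1}+O(\rho)\big)\rho^{\sigma-2}.
\end{equation}
For large $C'$, the function $-\log\rho-C'\rho$ is thus a supersolution near the edge. Add a constant and extend it to a smooth function $\psi\ge1$ on $M\setminus\Sigma$. Then $(\triangle_g+Z)\psi\le C\psi$.

The function $u-a-\varepsilon e^{\Lambda t}\psi$ is negative at $t_0$ and near the edge. If $\Lambda$ is large, it cannot have a first zero. Let $\varepsilon\to0$.
\end{proof}

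\subsection{The scalar curvature}

Fix $\delta>0$ and work near the edge for $t\ge\delta$. In this subsection, $O(\rho^\sigma)$ includes the corresponding bounds for all scaled derivatives. By Lemma \ref{lem:interior},
\[
g^\perp=O(\rho^{1+\alpha}),\qquad Y(h),\ Z^\perp=O(\rho^\alpha),\qquad \Rm=O(\rho^{\alpha-1}).
\]

{\bf Step 1.} We show that $R^{\av}$ is bounded. Expand the right hand side of \eqref{eqn:quasi} about $g^{\av}$ and take the average. The terms linear in $g^\perp$ have invariant coefficients, so their average is zero. The largest remaining terms are
\[
g^\perp*\partial^2g^\perp,\qquad \partial g^\perp*\partial g^\perp,\qquad Y*\partial g^\perp,\qquad g^\perp*\partial Y ,
\]
and all of them are $O(\rho^{2\alpha})$. Hence the unfolding of $g^{\av}$ satisfies
\[
\partial_tg^{\av}-(g^{\av})^{ab}\partial_a\partial_bg^{\av}=B(x,g^{\av},\partial g^{\av})+O(\rho^{2\alpha}).
\]
By Lemma \ref{lem:calculus}(4), the coefficients and the right hand side are $C^\alpha$ across the edge. The first spatial derivatives of $g^{\av}$ are bounded. Its second spatial derivatives and its time derivative are $O(\rho^{\alpha-1})$, hence in $L^2$. So $g^{\av}$ is a strong solution across the edge, and it is of class $C^{2+\alpha}$ for $t\ge2\delta$. The same expansion applied to the scalar curvature gives
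\[
R^{\av}=R(g^{\av})+O(\rho^{2\alpha}),
\]
which is bounded.

\smallskip
{\bf Step 2.} We show that $R^\perp$ is bounded. Away from the edge,
\begin{equation}\label{eqn:R}
\partial_tR=\triangle_gR+ZR+2\abs{\Ric}^2 .
\end{equation}
Let $L=\triangle_{g^{\av}}+Z^{\av}$, which commutes with rotations. The bounds above give $(\partial_t-L)R=O(\rho^{2\alpha-2})$, and so the same holds for $R^\perp$.

Put $U=\norm{R^\perp}_{L^2(d\theta)}$, and split $\nabla R^\perp$ into its parts orthogonal and parallel to $\partial_\theta$. The Cauchy--Schwarz inequality for the first part and the Poincar\'e inequality on the circle for the second yield
\[
\int\abs{\nabla R^\perp}^2d\theta\ge\abs{\nabla U}^2+\abs{\partial_\theta}^{-2}U^2 ,
\]
with norms taken in $g^{\av}$. Therefore, wherever $U>0$,
\begin{equation}\label{eqn:U}
\big(\partial_t-L+\abs{\partial_\theta}^{-2}\big)U\le C\rho^{2\alpha-2}.
\end{equation}
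Let $\zeta(t)$ be a cut-off function which vanishes at $\delta$ and equals $1$ for $t\ge2\delta$. Since $U\le C\rho^{\alpha-1}$, the function $\zeta U$ also satisfies \eqref{eqn:U}.

We have $\abs{\partial_\theta}^{-2}=(\nu^2s^{-1}+O(\rho))\rho^{-2}$ and $\nu>1$. By \eqref{eqn:powers}, applied to the averaged data, the operator in \eqref{eqn:U} is positive on $\rho^{-1}$ in some region $\rho\le\rho_0$. There, $C'+\varepsilon\rho^{-1}$ is a supersolution for large $C'$ and every $\varepsilon>0$. It exceeds $\zeta U$ at $t=\delta$, at $\rho=\rho_0$ and near the edge. Hence $\zeta U\le C'$. Scaled interior estimates now bound $R^\perp$ pointwise for $t\ge3\delta$.

Thus $R$ is bounded for $t\geq3\delta$. By \eqref{eqn:R} and Lemma \ref{lem:maximum} applied to $-R$, its infimum is nondecreasing. Since $\delta$ is arbitrary, Theorem \ref{thm:main3} is proved. \qed

\section{The curvature tensor and the angle $\pi$}\label{sec:angle}

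In this section, we prove Theorem \ref{thm:main4}. Both parts are governed by the term $\rho^\nu\cos\theta$, whose Hessian has size $\rho^{\nu-2}$.

\subsection{Angles less than $\pi$}

Here $2+\alpha<\nu$, so the proof of Theorem \ref{thm:main1} works with $k=2$. It gives $g\in\E^{2,\alpha}$, and in particular $g$ has bounded curvature. By Lemma \ref{lem:interior}, $g$ is smooth on $(M\setminus\Sigma)\times[0,T]$.

The vector field $Z=W(g)$ now lies in $\E^{1,\alpha}$. By Lemma \ref{lem:calculus}(4), $\abs{Z\rho}\le C\rho$, so no trajectory of $\pm Z$ reaches the edge in finite time. The flow $\varphi_t$ of $-Z$ therefore consists of diffeomorphisms of $M\setminus\Sigma$. The metrics $\bar g(t)=\varphi_t^*g(t)$ have the required properties.

\subsection{Angles greater than $\pi$}

Now $1<\nu<2$. We first construct a solution of the linearized equation on $K$ with unbounded curvature. Take nonzero nonnegative functions $\xi\in C_c^\infty((1,2))$ and $\zeta\in C_c^\infty(\Real^m)$, and set
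\[
f=\cos\theta\cdot(e^{t\triangle_y}\zeta)(y)\int_0^\infty\frac1{2t}e^{-(\rho^2+r^2)/4t}I_\nu\Big(\frac{\rho r}{2t}\Big)\xi(r)\,r\,dr ,
\]
where $I_\nu$ is the modified Bessel function. This solves the heat equation on $K$ with initial value $f_0=\xi(\rho)\zeta(y)\cos\theta$. The power series of $I_\nu$ shows that, near the edge,
\[
f=\re(w^\nu)\,\Phi(\rho^2,y,t),
\]
with $\Phi$ smooth and $\Phi(0,y,t)>0$ for $t>0$.

The tensor $H=f\,(dy^1)^2$ lies in $\E^{1,\alpha}$. Since $Y(H)=0$, it satisfies $\cL H=0$. Up to sign, the components of its linearized curvature include $\frac12\partial_a\partial_bf$ for $a,b$ in the cone directions. These have size $\rho^{\nu-2}$, so the linearized curvature of $H(t)$ is unbounded for every $t>0$.

Fix any background metric on $M$. Use an edge chart of $M_\lambda$ to transplant $H(0)$, and let $g^\lambda$ be the solution of Proposition \ref{prop:small} with initial value $\tg+\lambda^{-1}H(0)$. The curvature of $\tg$ on $M_\lambda$ is $O(\lambda^{-2})$, and hence
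\[
\norm{g^\lambda-\tg}_1\le C\lambda^{-1},\qquad\sup\abs{\Rm(g^\lambda(0))}\le C\lambda^{-1}.
\]
Along a subsequence, $\lambda(g^\lambda-\tg)$ converges on compact subsets of $K\times[0,1]$, together with two spatial derivatives. By \eqref{eqn:Q}, the limit is an $\E^{1,\alpha}$ solution of $\cL h=0$ with initial value $H(0)$. By Proposition \ref{prop:model}, it equals $H$. Consequently $\lambda\Rm(g^\lambda)$ converges locally to the linearized curvature of $H$.

Let $\tau_\lambda$ be the supremum of the times $\tau\le1$ such that $g^\lambda$ has bounded curvature on $[0,\tau]$. The function $u=\abs{\Rm}^2$ satisfies
\[
\partial_tu\le\triangle_gu+Zu+C_nu^{3/2}.
\]
For large $\lambda$, Lemma \ref{lem:maximum} and continuity on $M\setminus\Sigma$ give
\begin{equation}\label{eqn:doubling}
\abs{\Rm(g^\lambda)}\le2C\lambda^{-1}\qquad\text{on }[0,\tau_\lambda].
\end{equation}
If $\tau_\lambda\ge1/2$ for all large $\lambda$, then \eqref{eqn:doubling} bounds the linearized curvature of $H(1/2)$, which is impossible. So $\tau_\lambda<1/2$ for some large $\lambda$.

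By \eqref{eqn:doubling}, the cone metric $g^\lambda(\tau_\lambda)$ has bounded curvature. By the definition of $\tau_\lambda$, the edge flow $g^\lambda(\tau_\lambda+t)$ has unbounded curvature on every interval $[0,\delta]$. Theorem \ref{thm:main2} shows that the same is true of every edge flow with this initial metric. \qed

\appendix

\section{Proof of Lemma \ref{lem:calculus}}\label{app:calculus}

We use three elementary facts. First, products, derivatives and homogeneous parts of invariant polynomials are invariant polynomials. Second, a monomial of degree $l$ centered at $(0,y_0,t_0)$ is $O(r^l)$ in every scaled norm on a cell of size $r$. Third, a polynomial of bounded degree is controlled by its restriction to a ball. So if $Q$ and $Q'$ are edge cells of size comparable to $r$ whose intersection contains a parabolic ball of comparable size, then
\begin{equation}\label{eqn:overlap}
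\abs{P_Q-P_{Q'}}_{l,Q}\le C_l\norm u_kr^{k+\alpha}.
\end{equation}
By iteration, the same holds for cells joined by a chain of bounded length.

For the product estimate in (2), take $P_Q(u)P_Q(v)$ and discard the terms of degree greater than $k$, which are $O(r^{k+1})$. The remaining errors are products of a term of size $r^{k+\alpha}$ with a term whose scaled norm is bounded. For $\Phi(x,u)$, replacing $u$ by $P_Q$ costs $O(r^{k+\alpha})$. The tensor $\Phi(x,P_Q)$ is smooth and invariant after unfolding, so we may use its Taylor polynomial.

For (1), use the truncation or the derivative of $P_Q$. The Christoffel symbols of $\tg$ are smooth and invariant, so they are covered by (2).

Statement (3) holds because edge cells are invariant under rotations and $P_Q^\perp=0$.

For (4), the polynomials $P_Q$ are constant, so $u$ oscillates by at most $C\norm u_0r^\alpha$ on a cell of size $r$. Consider two points at parabolic distance $d$. If both are at distance at least $d$ from the edge, the H\"older bound follows from the estimates on cells. Otherwise, move both radially through dyadic cells to distance about $d$ from the edge, and join them there by a bounded chain. By \eqref{eqn:overlap}, the total change of $u$ is bounded by a geometric series with sum $C\norm u_0d^\alpha$. The boundary values are limits of the $P_Q$, and so they are invariant. An invariant constant vector is tangent to the edge. If $V\in\E^{1,\alpha}$, then $\partial V$ is bounded, and the last assertion follows by integrating from the edge.

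For (5), an edge cell of $M_\lambda$ is an edge cell of $M$ of size at most $1/\lambda$. Rescaling multiplies the coefficients of degree $l$ of $P_Q$ by $\lambda^{-l}$, and the constant in the remainder estimate by $\lambda^{-k-\alpha}$. By (4), the constant term is at most $C\sup\abs{u(0)}+o(1)$. On an interior cell, each derivative or H\"older seminorm of order $l>0$ of $u_\lambda$ is at most $C(u)\lambda^{-l}(1+\rho^{k+\alpha-l})$. Here $\rho\ge c/\lambda$ is measured on $M$, so this bound tends to zero. \qed

\section{A heat potential estimate}

\begin{lem}\label{lem:potential}
Suppose that $\abs F\le\min\{\abs w,1\}^{\alpha-1}$ on $(\mathbb C\times\Real^m)\times[0,1]$. Then the heat potential of $F$ is bounded in the parabolic space $C^{1+\alpha}$ by a constant depending only on $n$ and $\alpha$.
\end{lem}

\begin{proof}
Extend $F$ by zero in time. The average of $\abs F$ over any parabolic ball of radius $r\le1$ is at most $Cr^{\alpha-1}$. Decompose the heat kernel smoothly into pieces supported at parabolic distance about $r=2^{-i}$ from the origin, $i\geq 0$, and a remainder supported away from the origin. For $t\le1$, the remainder contributes a function with bounded derivatives of all orders. The piece at scale $r$ contributes a function $u_r$ with
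\[
\abs{\partial_x^{\,l}\partial_t^{\,j}u_r}\le Cr^{1+\alpha-l-2j}.
\]
Consider two points at parabolic distance $d$. The difference of $\partial_xu$ between them is at most
\[
C\sum_{r\le d}r^\alpha+C\sum_{r>d}d\,r^{\alpha-1}\le Cd^\alpha .
\]
If the two points have the same spatial coordinates, the difference of $u$ is at most
\[
C\sum_{r\le d}r^{1+\alpha}+C\sum_{r>d}d^2r^{\alpha-1}\le Cd^{1+\alpha}.\qedhere
\]
\end{proof}

\end{document}
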